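\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\def\C{{\mathbb C}}\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}
\def\g{{\mathfrak g}}\def\k{{\mathfrak k}}\def\p{{\mathfrak p}}
\def\l{{\mathfrak l}}\def\n{{\mathfrak n}}\def\q{{\mathfrak q}}\def\t{{\mathfrak t}}
\def\Ga{\Gamma}\def\ga{\gamma}\def\ph{\varphi}\def\eps{\varepsilon}\def\bs{\backslash}
\def\CO{{\cal O}}\def\CH{{\cal H}}\def\CE{{\cal E}}\def\CM{{\cal M}}\def\CP{{\cal P}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\def\prf{\noindent{\bf Proof: }}
\def\qed{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
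\numberwithin{equation}{section}

\begin{document}

\title{Equivariant holomorphic torsion\\ of locally symmetric orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\bigskip
\begin{center}{\bf Introduction}\end{center}

Ray and Singer \cite{RS} expressed the holomorphic torsion of a Riemann surface through Selberg's zeta function, and Fried \cite{Fr} extended this to complex hyperbolic manifolds. In higher rank Deitmar \cite{D1,D3} showed that the quotient of the torsion by the $L^2$-torsion is a special value of a geometric zeta function, for a connected group, a neat lattice and a unitary twist. His equivariant formula \cite{D2} assumes in addition that the symmetric space is irreducible, that the coefficients are flat, and that the isometry has order two and lifts to the identity component. Higher orders are mentioned there in a remark. Moscovici and Stanton \cite{MS} treat homogeneous coefficients for groups with one class of cuspidal maximal parabolic subgroups, under an Ansatz which fails for some groups by Frahm's appendix to their paper. They ask for a canonical zeta function which depends neither on the Ansatz nor on a compactification.

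We construct such a function and prove the torsion formula without these hypotheses. For real analytic torsion, formulas of this kind are due to Shen \cite{Sh1,Sh2} and Shen and Yu \cite{SY}. Li \cite{Li} has one for equivariant eta invariants, with a zeta function continued along the real axis.

Let $X$ be any Hermitian symmetric space of noncompact type. Let $G$ be a finite extension of an open subgroup of its group of holomorphic isometries, so $G$ may be disconnected. Let $\Ga\subset G$ be discrete and cocompact, possibly with torsion. As coefficients take any homogeneous Hermitian bundle, twisted by any finite dimensional representation $\ph$ of $\Ga$, unitary or not.

A nonelliptic $\ga\in\Ga$ translates a geodesic by a length $\ell_\ga$, with holonomy $m_\ga$. From the forms invariant under the horospherical group of this geodesic we obtain a Dirac operator $D$ on the space of parallel geodesics, and a selfadjoint endomorphism $\Xi$ commuting with $D$. Let $\ind_\xi(m_\ga)$ be the local Lefschetz density of $D$ on the $\xi$-eigenbundle of $\Xi$. Let $\Delta(\ga)^2=|\det(1-P_\ga)|$, where $P_\ga$ is the hyperbolic part of the Poincar\'e map. For $\Re(s)\gg0$ put
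$$
Z(s)=\exp\Bigg(\sum_{[\ga]}\frac{\vol(\Ga_\ga\bs G_\ga)\tr\ph(\ga)}{\Delta(\ga)}\sum_\xi\ind_\xi(m_\ga)\frac{e^{-(s+|\xi|)\ell_\ga}}{\ell_\ga}\Bigg),
$$
the sum running over all nonelliptic conjugacy classes. We show that $Z$ is meromorphic on $\C$ and that
$$
\lim_{s\to0}s^{-n_0}Z(s)=c(\Ga,\ph)\,\frac{T}{T^{(2)}},
$$
where $T$ is the holomorphic torsion, $T^{(2)}$ is the $L^2$-torsion, and $n_0$ and $c(\Ga,\ph)$ are explicit (Theorem \ref{main}). For unitary $\ph$ the factors of $Z$ satisfy a Riemann hypothesis.

Now let $g$ be a holomorphic isometry of $\Ga\bs X$ which acts on the coefficients, and let $\ph$ be unitary. Summing over the classes in $g\Ga$ gives a function $Z^g$. Whatever the order of $g$ and its component in $G$, the same formula holds with the equivariant torsions (Theorem \ref{equiv}). The order of $Z^g$ at each point is the value at $g$ of a virtual character, and $Z^g$ is meromorphic exactly when these values are integers.

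The continuation in \cite{D2,D3} rests on a Lefschetz formula for a Cartan subgroup of splitrank one in a connected group; see \cite{D4} for nonunitary twists. This misses some of the geodesics we need. For example, the interchange of the factors in a product of two curves contributes geodesics in the diagonal direction. We keep Deitmar's idea of combining a test function on a split torus with an index function on a Levi subgroup. But we replace character theory by a transfer operator, whose determinant is shown to be entire by the method of Ruelle \cite{Ru} and Liverani \cite{Lv}.

Compactness of $\Ga\bs X$ is the one restriction which remains. We prove nothing about noncompact quotients of finite volume.

\begin{center}{\bf Notation}\end{center}

Gothic letters denote real Lie algebras, and a subscript $\C$ denotes complexification. A subscript $\ga$ marks a centralizer. We write $R(Y)$ for the left invariant vector field given by $Y$, and $\str$ for the supertrace. A weight is the real linear form through which $-iY$ acts, for $Y$ in the Lie algebra of a compact torus. The Haar measure of a reductive group acting on a symmetric space is the Riemannian volume times the measure of mass one on a stabilizer. Orbital integrals are written $\CO_\ga(f)=\int_{G_\ga\bs G}f(x^{-1}\ga x)\,dx$.

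\section{Determinants and torsion}
\subsection{Classical theory}

Give $X$ an invariant K\"ahler metric. Let $G$ be a Lie group with a homomorphism to the group of holomorphic isometries of $X$ which has finite kernel and open image. Write $X=G/K$ and $\g=\k\oplus\p$. Let $B$ be the invariant form on $\g$ extending the metric of $\p$, and $\Omega$ its Casimir element. The complex structure of $\p$ is $J=\ad z_0$, with $z_0\in\k$ fixed by $K$.

A finite dimensional unitary representation $\tau$ of $K$ defines a holomorphic Hermitian bundle on $X$. All our constructions are additive in $\tau$, so we take $\tau$ irreducible. The $(0,q)$-forms with values in the bundle are the $K$-equivariant functions on $G$ with values in $\sigma_q=\wedge^q(\p^{0,1})^*\otimes\tau$. Put $\sigma=\bigoplus_q\sigma_q$. If $(Z_j)$ is an orthonormal basis of $\p^{0,1}$ and $\epsilon_j$ is exterior multiplication by the dual basis, then $\bar\partial=\sum_j\epsilon_jR(Z_j)$. Parthasarathy's formula \cite{Pa} (see also \cite[Lemma 1.1]{MS}) reads
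\begin{equation}\label{kodaira}
\square:=2(\bar\partial+\bar\partial^*)^2=-\Omega+c,\qquad c=|\Lambda|^2-|\rho|^2 .
\end{equation}
Here $\rho$ is the half sum of positive roots of $\g_\C$, and $\Lambda$ is the sum of a highest weight of $\tau$, the half sum $\rho_c$ of positive compact roots and the half sum $\rho_n$ of the weights of $\p^{1,0}$. In degree $q$ write $e^{-t\square}s(x)=\int_Gk_t^q(y)s(xy)\,dy$, and put
$$
f_t=\sum_q(-1)^qq\,\tr k_t^q .
$$

Let $\Ga\subset G$ be discrete and cocompact, and let $\ph$ be a finite dimensional representation of $\Ga$. Let $\square_{q,\ph}$ be $\square\otimes1$ acting on the $(0,q)$-forms with $s(\ga x)=\ph(\ga)s(x)$. For nonunitary $\ph$ this is the nonselfadjoint Laplacian of Cappell and Miller \cite{CM}. Its spectrum is discrete, with finitely many eigenvalues in each left half plane. Since $\|\ph(\ga)\|$ grows at most exponentially and $k_t^q$ has Gaussian decay, the trace formula holds (see \cite{Mu,Sh2}):
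\begin{equation}\label{trace}
\vartheta(t):=\sum_q(-1)^qq\,\tr e^{-t\square_{q,\ph}}=\sum_{[\ga]}v(\ga)\CO_\ga(f_t),
\end{equation}
where $v(\ga)=\vol(\Ga_\ga\bs G_\ga)\tr\ph(\ga)$. For $\Re(z)\gg0$ let
$$
\CM[\vartheta](z)=-\frac{d}{ds}\Big|_{s=0}\frac1{\Gamma(s)}\int_0^\infty t^{s-1}e^{-tz}\vartheta(t)\,dt,
$$
the continuation in $s$ coming from the small time expansion. Then
$$
T(z):=\exp\CM[\vartheta](z)=\prod_q\det(\square_{q,\ph}+z)^{(-1)^qq}.
$$
Splitting off finitely many eigenvalues shows that $T(z)$ is meromorphic on $\C$ and that
\begin{equation}\label{T}
T(z)=z^b\,(T+O(z)),\qquad T\ne0,
\end{equation}
where $b$ is the sum of $(-1)^qq$ times the dimension of the generalized kernel of $\square_{q,\ph}$. The number $T$ is the {\bf holomorphic torsion}, normalized as in \cite{D2}.

For the equivariant theory let $\Ga$ be normal of finite index in $\Ga'\subset G$, put $F=\Ga'/\Ga$, and let $\ph$ be a unitary representation of $\Ga'$. An element $g\in\Ga'$ acts on forms by $gs(x)=\ph(g)s(g^{-1}x)$. Inserting $g$ in the traces defines $\vartheta_g$, $b_g$ and $\log T_g(z)=\CM[\vartheta_g](z)$ for $\Re(z)>0$. The {\bf equivariant torsion} $T_g$ is given by $\log T_g(z)=b_g\log z+\log T_g+o(1)$ as $z\to0$.

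This setting covers every holomorphic isometry of $\Ga\bs X$, because the normalizer of a lattice is discrete. It also covers every unitary lift of the isometry to the flat bundle. Indeed, such a lift is a direct sum of scalar multiples of lifts that come from extensions of $\ph$ to $\langle\Ga,g\rangle$, and our formulas are linear in the lift once logarithms are taken.

The multiplicity space of an irreducible character $\chi$ of $F$ is the space of forms for $(\Ga',\ph\otimes\bar\chi)$. So $\vartheta_g=\sum_\chi\chi(g)\,\vartheta_{\Ga',\ph\otimes\bar\chi}$. The geometric counterpart is the following.

\begin{lemma}\label{reduce}
Let $\Phi$ be a class function on $G$. If the sums converge absolutely, then
$$
\sum_{[\ga]_\Ga\subset g\Ga}v(\ga)\Phi(\ga)=\sum_\chi\chi(g)\sum_{[\ga]_{\Ga'}}v_{\Ga',\ph\otimes\bar\chi}(\ga)\Phi(\ga).
$$
\end{lemma}

\prf Let $\Ga''$ be the preimage in $\Ga'$ of the centralizer $F_g$. By orthogonality of characters the right side is $|F_g|$ times the sum of $v_{\Ga',\ph}\Phi$ over the $\Ga''$-classes in $g\Ga$. The class of $\ga$ splits into $[\Ga'':\Ga\Ga'_\ga]$ classes under $\Ga$. Passing from $\Ga'_\ga$ to $\Ga_\ga$ multiplies the volume by $[\Ga'_\ga:\Ga_\ga]$. The product of these two indices is $|F_g|$. \qed

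\subsection{$L^2$-theory}

The $L^2$-torsion comes from the finitely many elliptic classes, that is, those which meet $K$. Let $\ga\in K$ have finite order. Write $\k^\perp,\p^\perp$ for the orthocomplements of $\k_\ga,\p_\ga$ in $\k,\p$, and put $\hat A(x)=\det^{1/2}\frac{x/2}{\sinh(x/2)}$. For $Y\in\k_\ga$ let
$$
J_\ga(Y)=\frac{\hat A(i\ad Y|\p_\ga)}{\hat A(i\ad Y|\k_\ga)}
\left[\frac{\det(1-\ga e^{-i\ad Y}|\k^\perp)}{\det(1-\ga|\k^\perp\oplus\p^\perp)\det(1-\ga e^{-i\ad Y}|\p^\perp)}\right]^{1/2},
$$
with the analytic square root which is positive at $0$. The formula of Bismut \cite[Theorem 6.1.1]{Bi}, extended to outer elements by the main theorem of Liu \cite{Liu}, gives
\begin{equation}\label{bismut}
\CO_\ga(\tr k_t^q)=\frac{e^{-t|\Lambda|^2}}{(4\pi t)^{\dim\g_\ga/2}}\int_{\k_\ga}J_\ga(Y)\tr\big(\sigma_q(\ga)e^{-i\sigma_q(Y)}\big)e^{-|Y|^2/4t}\,dY .
\end{equation}
(Liu works with representations of $K^0\rtimes\langle\Ad\ga\rangle$. On each irreducible summand for the group $\langle K^0,\ga\rangle$ we get one by rescaling $\sigma_q(\ga)$.)

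Expanding the integrand at $Y=0$ gives a small time expansion of $\CO_\ga(f_t)$. Large times are controlled by the next result; compare \cite{SST} for $\ga=1$.

\begin{proposition}\label{large}
There is $b_\ga\in\C$ such that $\CO_\ga(f_t)=b_\ga+O(t^{-1/2})$ as $t\to\infty$.
\end{proposition}

\prf Let $\t$ be a Cartan subalgebra of $\k_\ga$. It contains $z_0$. For $Y\in\t$ let $u_j=\zeta_je^{\beta_j(Y)}$ be the eigenvalues of $\ga e^{-i\ad Y}$ on $\p^{1,0}\cong(\p^{0,1})^*$. No $\beta_j$ is zero, since $\beta_j(z_0)\ne0$. The weighted trace on the exterior algebra is $\prod_j(1-u_j)\sum_ju_j/(u_j-1)$.

Up to a constant, the factors of $J_\ga$ coming from $\p$ give
$$
e^{\rho_n}\prod_{\zeta_j=1}\beta_j\,\Big/\prod_j(1-u_j).
$$
The factors coming from $\k$, multiplied by the density in Weyl's integration formula, give the product of the positive roots of $\k_\ga$ times a linear combination of exponentials of weights $\frac12\sum\pm\alpha|_\t$. Here $\alpha$ runs through the positive roots of $\k_\C$, for a Cartan subalgebra containing $\t$.

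Let $\varpi$ be the product of the positive roots of $(\g_\ga,\t)$, so that $\dim\g_\ga=\dim\t+2\deg\varpi$. It follows that $\CO_\ga(f_t)$ is a finite linear combination of terms
$$
t^{-\dim\g_\ga/2}e^{-t|\Lambda|^2}\int_\t\varpi(Y)\,G_j(\beta_j(Y))\,e^{\mu(Y)-|Y|^2/4t}\,dY,\qquad G_j(y)=\frac{\zeta_je^y}{\zeta_je^y-1}.
$$
Each $\mu$ is the restriction of a point in the convex hull of the orbit of $\Lambda$ under the compact Weyl group, so $|\mu|\le|\Lambda|$. Substituting $2t\mu+\sqrt t\,Y$ for $Y$ turns such a term into
$$
e^{-t(|\Lambda|^2-|\mu|^2)}\int_\t\varpi(2\mu+Y/\sqrt t)\,G_j\big(\beta_j(2t\mu+\sqrt t\,Y)\big)\,e^{-|Y|^2/4}\,dY .
$$
Write $G_j={\bf 1}_{(0,\infty)}+\tilde G_j$. The first summand gives a constant plus $O(t^{-1/2})$. If $\zeta_j\neq1$, then $\tilde G_j$ is integrable and contributes $O(t^{-1/2})$. If $\zeta_j=1$, then $\beta_j$ divides $\varpi$ and $y\tilde G_j(y)$ is bounded, so the contribution is $O(t^{-1})$. \qed

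Thus $\log T_\ga^{(2)}(z):=\CM[\CO_\ga(f_t)](z)$ is holomorphic for $\Re(z)>0$. By dominated convergence,
\begin{equation}\label{T2}
\log T^{(2)}_\ga(z)=b_\ga\log z+\log T^{(2)}_\ga+o(1)\qquad(z\to0,\ \Re(z)>0),
\end{equation}
where $\log T^{(2)}_\ga$ is the usual value, obtained by subtracting $b_\ga$ and splitting the Mellin integral at $t=1$. The {\bf $L^2$-torsion} and the number $b^{(2)}$ are defined by
$$
\log T^{(2)}=\sum_{[\ga]\ \rm elliptic}v(\ga)\log T^{(2)}_\ga,\qquad b^{(2)}=\sum_{[\ga]\ \rm elliptic}v(\ga)b_\ga,
$$
and $T^{(2)}(z)$ is defined likewise. Summing over the elliptic $\Ga$-classes in $g\Ga$ instead gives $T_g^{(2)}$, $b_g^{(2)}$ and $T_g^{(2)}(z)$. If $g$ has no fixed point on $\Ga\bs X$, then $T_g^{(2)}=1$.

\section{The trace of the heat kernel}
\subsection{The horospherical complex}

Fix a unit vector $H\in\p$ and let $L$ be its centralizer in $G$. Then $L=\exp(\R H)\times M$ with $M=K_M\exp\p_M$, where $K_M=K\cap L$ and $\p_M$ is the orthocomplement of $H$ in $\p\cap\l$. Put $X_M=M/K_M$ and write elements of $L$ as $l=e^{rH}m$. Let $|m|$ be the distance by which $m$ moves the base point of $X_M$.

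Let $\n$ and $\bar\n$ be the sums of the positive and of the negative eigenspaces of $\ad H$. Put
$$
\delta(l)=|\det(\Ad l|\n)|,\qquad\Delta(l)=|\det(1-\Ad l|\n\oplus\bar\n)|^{1/2}.
$$
Define $H_\rho\in\p\cap\l$ by $B(H_\rho,Y)=\frac12\tr(\ad Y|\n)$ for $Y\in\l$. If $(X_i)$ is a basis of $\n$ consisting of eigenvectors of $\ad H$, with dual basis $(\bar X_i)$ of $\bar\n$, then
\begin{equation}\label{casimir}
\Omega=\Omega_L-2H_\rho+2\sum_iX_i\bar X_i,\qquad\Omega_L=H^2+\Omega_M .
\end{equation}

We have $G=NLK$ and $dx=\delta(l)^{-1}dn\,dl\,dk$. Identify a left $N$-invariant form $s$ with the section $\delta^{-1/2}s|_L$ over $\R\times X_M$. This is an isometry for the invariant measure on $N\bs G$, so it preserves formal adjoints. By (\ref{kodaira}) and (\ref{casimir}) it turns $\square$ into
\begin{equation}\label{boxL}
-\partial_r^2-\Omega_M+|H_\rho|^2+c .
\end{equation}

Choose the basis $(Z_j)$ with $Z_0=(H+iJH)/\sqrt2$. This vector is fixed by $K_M$. Let $\iota_0$ be the adjoint of $\epsilon_0$, and let $W$ be the kernel of $\iota_0$ in $\sigma$. It is a graded $K_M$-module, and $\sigma=W\oplus\epsilon_0W$. The operator $S={\rm sign}(\ad H)$ maps $\p$ to $\k$. Define a degree preserving endomorphism of $W$ by
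$$
\Xi=B(H_\rho,H)+\sqrt2\,\iota_0\sum_j\epsilon_j\,\sigma(SZ_j).
$$

\begin{lemma}\label{dirac}
The endomorphism $\Xi$ is selfadjoint and commutes with $K_M$. There is an odd, formally selfadjoint, $M$-invariant first order operator $D$ on the bundle over $X_M$ given by $W$, which commutes with $\Xi$ and satisfies
$$
D^2+\Xi^2=-\Omega_M+|H_\rho|^2+c .
$$
\end{lemma}

\prf If $Z\in\p_\C$ has component $Z^\l$ in $\l_\C$, then $Z-Z^\l+SZ\in\n_\C$. Hence on $N$-invariant forms ${\bf d}=\sqrt2\,\bar\partial$ becomes
$$
{\bf d}=\sqrt2\sum_j\epsilon_j\big(R(Z_j^\l)+B(H_\rho,Z_j)+\sigma(SZ_j)\big).
$$
For $Y\in\l$ we have $B(JH,Y)=B(z_0,[H,Y])=0$. So $Z_0^\l=H/\sqrt2$, and the other $Z_j^\l$ lie in $\p_{M,\C}$. Moreover $\epsilon_0$ is exterior multiplication by $\sqrt2\,\bar\partial r$, so it anticommutes with ${\bf d}$. With respect to $W\oplus\epsilon_0W$ we therefore have
$$
{\bf d}=\begin{pmatrix}{\bf d}_b&0\\ \partial_r+\Xi&-{\bf d}_b\end{pmatrix},
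$$
where ${\bf d}_b$ is an $M$-invariant operator on $X_M$ and $\Xi$ commutes with $K_M$. The equation ${\bf d}^2=0$ gives ${\bf d}_b^2=0$ and $[\Xi,{\bf d}_b]=0$.

Put $D={\bf d}_b+{\bf d}_b^*$. The upper left entry of $\square={\bf d}{\bf d}^*+{\bf d}^*{\bf d}$ is
$$
D^2-\partial_r^2+(\Xi^*-\Xi)\partial_r+\Xi^*\Xi .
$$
Comparing with (\ref{boxL}) gives $\Xi^*=\Xi$ and the stated identity. Since $\Xi$ is selfadjoint, it also commutes with ${\bf d}_b^*$. \qed

Fix an eigenvalue $\xi$ of $\Xi$ and restrict $D$ to the eigenspace $W_\xi$. Let $\CP_R$ be the space of even functions on $\R$ whose Fourier transform is smooth and supported in $[-R,R]$. For $h\in\CP_R$, finite propagation speed \cite{CGT} shows that $h(D)$ has a smooth convolution kernel $k_h$ on $M$ supported in $|m|\le R$. Put $F_h=\str k_h$.

We call $H$ {\bf admissible} if $K_M$ fixes no nonzero vector of $\p_M$. Parts (a) and (b) below are the McKean--Singer argument. The vanishing in (c) follows an idea of Moscovici and Stanton \cite[Lemma 1.3]{MS}.

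\begin{lemma}\label{index}
\begin{itemize}
\item[(a)] If $h\in\CP_R$ and $h(0)=0$, then $F_h$ is a finite sum of derivatives, along vector fields of the conjugation action, of smooth functions supported in $|m|\le R$.
\item[(b)] For $m\in K_M$ there is a number $\ind_\xi(m)$ such that $\CO^M_m(F_h)=h(0)\ind_\xi(m)$ for all $R$ and all $h\in\CP_R$, and also for $h(x)=e^{-tx^2}$.
\item[(c)] If $H$ is not admissible, then $F_h=0$. The admissible vectors form finitely many $K$-orbits.
\end{itemize}
\end{lemma}

\prf (a) Write $h(x)=xh_1(x)$. The kernel $k$ of $h_1(D)$ is odd and supported in $|m|\le R$. Write $D=c_0+\sum_ic_iR(Y_i)$, with odd endomorphisms $c_i$ and $Y_i\in\p_M$. Let $L_i$ and $R_i$ denote differentiation along left and right translation by $\exp(\R Y_i)$. The kernel of $2h(D)=Dh_1(D)+h_1(D)D$ is
$$
c_0k+kc_0-\sum_i\big(c_i\,L_ik+R_ik\,c_i\big).
$$
Hence $2F_h=\sum_i(R_i-L_i)\str(c_ik)$.

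(b) The first assertion follows from (a). For the second apply the same argument to $e^{-tx^2}-h(x)$, where $h\in\CP_R$ and $h(0)=1$. The kernels and their derivatives now decay faster than any exponential, by finite propagation speed. This suffices, because the mass of a ball for the measure $\CO^M_m$ grows at most exponentially.

(c) The symbol of $D$ at a nonzero $K_M$-fixed vector is an isomorphism of $K_M$-modules between the even and odd parts of $W_\xi$. Since $h(D)$ is a function of $\Omega_M$, we get $F_h=0$.

The vector $H_\rho$ is fixed by $K_M$, so an admissible $H$ equals $H_\rho/|H_\rho|$. Conjugate $H$ into a fixed maximal abelian subspace of $\p$. Then $H_\rho$ is the half sum of the restricted roots which are positive on $H$, and there are only finitely many such sums. \qed

Letting $t\to0$ in (b) shows that $\ind_\xi(m)$ is the local Lefschetz density of $D$ along the fixed set of $m$ in $X_M$. If this set is a point, then
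$$
\ind_\xi(m)=\frac{\str(m|W_\xi)}{\det(1-m|\p_M)}.
$$

\subsection{The heat trace}

A nonelliptic $\ga\in\Ga$ is conjugate in $G$ to an element $l=e^{\ell_\ga H}m_\ga$ with $\ell_\ga>0$, $|H|=1$ and $m_\ga\in K_M$. The element $l$ determines $\ell_\ga H$, since $\ell_\ga\ad H$ is the logarithm of the positive part of $\Ad l$. Hence $G_l\subset L$, and $\ga$ determines the $K$-orbit of $H$. Let $\CE_H$ be the set of classes $[\ga]$ belonging to this orbit, and put
$$
c_\xi(\ga)=\frac{v(\ga)\ind_\xi(m_\ga)}{\Delta(l)} .
$$
From now on $H$ runs through representatives of the admissible orbits, and $\xi$ runs through the eigenvalues of the corresponding $\Xi$.

\begin{theorem}\label{heat}
We have
$$
\vartheta(t)=\sum_{[\ga]\ \rm elliptic}v(\ga)\CO_\ga(f_t)-\sum_H\sum_{[\ga]\in\CE_H}\sum_\xi c_\xi(\ga)\,e^{-t\xi^2}\,\frac{e^{-\ell_\ga^2/4t}}{\sqrt{4\pi t}} .
$$
\end{theorem}

\prf Let $\ga$ be conjugate to $l$ as above. Use $G=LNK$ and the substitution $n\mapsto n^{-1}lnl^{-1}$, whose Jacobian is $|\det(1-\Ad l|\n)|$. This gives
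$$
\CO_\ga(f_t)=\Delta(l)^{-1}\CO_l^L(f_t^L),\qquad f_t^L(y)=\delta(y)^{-1/2}\int_Nf_t(ny)\,dn .
$$
The same transform of $k_t^q$ is the kernel of $e^{-t\square}$ on $N$-invariant forms. By uniqueness for the heat equation it is the heat kernel of (\ref{boxL}).

As a $K_M$-module $\sigma_q=W^q\oplus W^{q-1}$, and so $\sum_q(-1)^qq\,\sigma_q=-\sum_q(-1)^qW^q$. Lemma \ref{dirac} now gives
$$
f_t^L(e^{rH}m)=-\frac{e^{-r^2/4t}}{\sqrt{4\pi t}}\sum_\xi e^{-t\xi^2}F_{h_t}(m),\qquad h_t(x)=e^{-tx^2},
$$
with $F_{h_t}$ formed on $W_\xi$. Apply Lemma \ref{index} and (\ref{trace}). \qed

\section{Flat determinants}

Fix $H$, put $P=\bar NL$, and let $\q$ be the Lie algebra of $P$. Identify $\g/\q$ with $\n$. For $0<\theta<1$ let
$$
P_\theta=\{p\in P:\|\Ad(p^{-1})|\g/\q\|\le\theta\},\qquad L^+=\{l\in L:\|\Ad(l^{-1})|\n\|<1\}.
$$
Then $P_\theta$ is a semigroup contained in $\bar NL^+$.

Let $\pi$ be right translation on $\CH=L^2(\Ga\bs G,\ph)$, formed with any smooth metric on the flat bundle. If $\ph$ is unitary we use the flat metric, and we allow $\CH$ to be any closed invariant subspace. Let $\CH^k$ be the Sobolev spaces and put $d=\dim G+1$. The inclusions $\CH^{k+d}\subset\CH^k$ are of trace class.

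Let $\Theta$ be the invariant distribution $f\mapsto\tr\pi(f)$. The conjugation map $G\times L^+\to G$ is a submersion, so $\Theta$ restricts to $L^+$ and to $\bar NL^+$. The map $(\bar n,l)\mapsto\bar nl\bar n^{-1}$ is a diffeomorphism of $\bar N\times L^+$ onto $\bar NL^+$ which commutes with the projections to $L^+$. Hence the second restriction is the pullback of the first.

Let $\psi$ be a smooth density on $P$ with compact support in $P_\theta$ and with values in the endomorphisms of a finite dimensional space $U$. Let $\psi_L$ be its pushforward to $L$. Put $Q=\pi(\psi)=\int_P\pi(p)\otimes\psi(p)$, acting on $\CH\otimes U$; we suppress $U$ from now on. The {\bf flat trace} of $Q$ is
$$
\tr^\flat Q=\langle\Theta|_{\bar NL^+},\tr\psi\rangle=\langle\Theta|_{L^+},\tr\psi_L\rangle .
$$
Note that $Q^n=\pi(\psi^{*n})$ and $(\psi^{*n})_L=\psi_L^{*n}$. We use the norms
$$
\|\psi\|=\int_P\|\pi(p)\|\,|\psi|,\qquad
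\|\psi\|_*=\sum_{\deg u\le d+2}\int_P\|\pi(p)\|\,\|\Ad p^{-1}\|^{d+2}\,|R(u)\psi| .
$$
Here $u$ runs through the monomials in a basis of $\q$, and densities are identified with functions by left Haar measure. We have $\|\psi^{*n}\|\le\|\psi\|^n$. Since derivatives fall on the last factor of a convolution, also $\|\psi^{*n}\|_*\le C^n$.

\begin{lemma}\label{quasi}
The essential spectral radius of $Q$ on $\CH^k$ is at most $\|\psi\|\theta^k$. Eigenvalues of larger modulus have smooth generalized eigenvectors and are bounded by $\|\psi\|$.
\end{lemma}

\prf For $Y_1,\dots,Y_k\in\g$ we have
$$
\pi(Y_1\cdots Y_k)Q^n=\int_P\psi^{*n}(p)\,\pi(p)\,\pi\big(\Ad(p^{-1})Y_1\cdots\Ad(p^{-1})Y_k\big).
$$
Split each factor according to $\g=\n\oplus\q$. The components in $\n$ have norm at most $\theta^n|Y_i|$. A component in $\q$ can be moved to the left, modulo terms of lower order, and removed by integration by parts on $P$. Therefore
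$$
\|Q^nv\|_k\le C_k(\|\psi\|\theta^k)^n\|v\|_k+C_{k,n}\|v\|_{k-1}.
$$
As $\CH^k\subset\CH^{k-1}$ is compact, the last term is arbitrarily small on the unit ball of a suitable subspace of finite codimension. This proves the first claim.

Outside the circle of radius $\|\psi\|\theta^k$ the resolvents on $\CH^k$ and on $\CH^{k'}$, $k'>k$, agree on $\CH^{k'}$. Hence so do the spectral projections. These have finite rank and $\CH^{k'}$ is dense, so their ranges lie in $\CH^{k'}$. Finally, $Q$ has norm at most $\|\psi\|$ on $\CH^0$. \qed

For $j\in C_c^\infty(\g)$ supported near $0$ and $0<\eps\le1$ put
$$
I_\eps(j)=\int_\g j(Y)\,\pi(\exp\eps Y)\,dY .
$$
This operator maps $\CH^k$ to $\CH^{k+d}$ with norm $O(\eps^{-d})$. So its trace norm on each $\CH^k$ is $O(\eps^{-d})$. Fix one $j$ of integral one, and write $I_\eps$ for $I_\eps(j)$.

\begin{lemma}\label{rate}
With a constant $C$ independent of $\psi$ and $\eps$,
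$$
|\tr^\flat\pi(\psi)|\le C\|\psi\|_*,\qquad|\tr(\pi(\psi)I_\eps)-\tr^\flat\pi(\psi)|\le C\eps\|\psi\|_* .
$$
\end{lemma}

\prf We may take $\psi$ scalar. For arbitrary $j$ put $t(\psi,j,\eps)=\tr(\pi(\psi)I_\eps(j))$. Then $|t|\le C_j\|\psi\|\eps^{-d}$.

Let $(E_a)$ be a basis of $\g$ with coordinates $y_a$, so that $\partial_\eps I_\eps(j)=\sum_a\pi(E_a)I_\eps(y_aj)$. For $p\in P_\theta$ write
$$
E_a=(1-\Ad p^{-1})Y_a(p)+V_a(p),\qquad Y_a(p)\in\n,\quad V_a(p)\in\q .
$$
The coefficients and their left invariant derivatives are $O(\|\Ad p^{-1}\|)$ on $P_\theta$. For a smoothing operator $I$, cyclicity of the trace gives
$$
\tr\big(\pi(p)\pi(E_a)I\big)=\tr\big(\pi(p)[\pi(Y_a(p)),I]\big)+\tr\big(\pi(p)\pi(V_a(p))I\big).
$$
In the last term we integrate by parts on $P$. For the other term, $[\pi(Y),I_\eps(j)]=I_\eps(j')$, where $-j'$ is the derivative of $j$ along the linear vector field $\ad Y$. This $j'$ does not depend on $\eps$.

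So $\partial_\eps t(\psi,j,\eps)$ is a finite sum of terms $t(\psi',j',\eps)$, where each $\psi'$ arises from $\psi$ by an operator of order at most one with coefficients as above. Iterating,
$$
|\partial_\eps^it(\psi,j,\eps)|\le C\|\psi\|_*\,\eps^{-d}\qquad(0\le i\le d+2).
$$
Taylor's formula at $\eps=1$ with integral remainder now shows that $t$ and $\partial_\eps t$ are $O(\|\psi\|_*)$, uniformly in $\eps$.

It remains to identify the limit at $\eps=0$. Near $P_\theta$ use the local coordinates $(Y,p)\mapsto e^Ype^{-Y}$ with $Y\in\n$. In them $\Theta$ is independent of $Y$. The right translate of $\psi$ by $x$ projects to a smooth density on $P$, which tends to $\psi$ with all derivatives as $x\to1$. So the limit is $\tr^\flat\pi(\psi)\int j$. \qed

\begin{theorem}\label{entire}
The {\bf flat determinant}
$$
{\det}^\flat(1-zQ)=\exp\Big(-\sum_{n\ge1}\frac{z^n}n\tr^\flat Q^n\Big)
$$
extends to an entire function of $z$. Its zeros are the inverses of the nonzero eigenvalues of $Q$ on smooth vectors.
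\end{theorem}

\prf By Lemma \ref{rate} there is $C>\max(1,\|\psi\|)$ such that
$$
|\tr(Q^nI_\eps)-\tr^\flat Q^n|\le\eps C^n
$$
for all $n$ and $\eps$. Given $0<a<1$, put $a'=a(a/C)^d$ and choose $k$ with $\|\psi\|\theta^k<a'$. By Lemma \ref{quasi} we have $Q=Q_1+Q_2$ on $\CH^k$, where $Q_1$ is the spectral part of modulus at least $a'$. It has finite rank and smooth range, and $\|Q_2^n\|=O(a'^n)$.

The smoothing operator $Q^nI_\eps$ has the same trace on $\CH^k$ as on $\CH^0$. Take $\eps=(a/C)^n$. Then
$$
\tr(Q_2^nI_\eps)=O(a'^n\eps^{-d})=O(a^n),\qquad\tr(Q_1^nI_\eps)=\tr Q_1^n+O(\eps C^n).
$$
Thus $\tr^\flat Q^n=\tr Q_1^n+O(a^n)$. So ${\det}^\flat(1-zQ)/\det(1-zQ_1)$ is holomorphic and without zeros for $|z|<1/a$. Now let $a\to0$. \qed

\section{Geometric zeta functions}

Fix $H$ and $\xi$. Choose $\eps_0>0$ so small that $e^{rH}m\in L^+$ whenever $r>0$ and $|m|\le\eps_0r$. For $u\in C_c^\infty(0,\infty)$ put
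$$
\mu_\CH(u)=\langle\Delta\cdot\Theta|_{L^+},\,u\otimes F_h\rangle,
$$
where $h\in\CP_R$, $h(0)=1$ and $R\le\eps_0\min\supp u$. By Lemma \ref{index}(a) this does not depend on $h$, so $\mu_\CH$ is a distribution on $(0,\infty)$.

If $\eta$ is a density of mass one on $\bar N$ and $\Psi$ is a density on $L$, we write $\eta\Psi$ for the product density on $P=\bar NL$. Its pushforward to $L$ is $\Psi$.

\begin{proposition}\label{lefschetz}
For $\CH=L^2(\Ga\bs G,\ph)$ we have
$$
\mu_\CH=\sum_{[\ga]\in\CE_H}c_\xi(\ga)\,\delta_{\ell_\ga}.
$$
There is $s_0$ such that $\sum|c_\xi(\ga)|e^{-s_0\ell_\ga}<\infty$, and such that $\mu_\CH(u(\cdot-x))=O(e^{s_0x})$ as $x\to\infty$ for every $u$ and every $\CH$ allowed above.
\end{proposition}

\prf By the trace formula $\Theta=\sum v(\ga)\CO_\ga$, a locally finite sum of measures on closed conjugacy classes. The conjugation map $G\times_LL^+\to G$ has Jacobian $\Delta^2$. So each class meets $L^+$ transversally, and $L$-classes are open in the intersection.

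Given $u$, we can therefore take $R$ so small that the only $L$-classes which contribute are those meeting the compact set $\{e^{rH}m:r\in\supp u,\ m\in K_M\}$. An element of $G$ which conjugates two points of this set fixes $H$. So a class $[\ga]$ contributes only if it lies in $\CE_H$, and then through the single $L$-class of $l=e^{\ell_\ga H}m_\ga$. On this class $\CO_\ga$ restricts to $\Delta^{-2}\CO_l^L$. The formula follows from Lemma \ref{index}(b).

The bound on $\mu_\CH$ is Lemma \ref{rate} applied to $\eta\,\Delta\cdot(u(\cdot-x)\otimes F_h)$. Its exponent does not depend on the subspace $\CH$. For trivial $\ph$ the measure $\Theta$ is positive. Replacing $F_h$ by a nonnegative majorant in $C_c^\infty(M)$, we get in the same way an exponential bound for $\sum_{x\le\ell_\ga\le x+1}|c_\xi(\ga)|$. For general $\ph$ use in addition $|\tr\ph(\ga)|\le Ce^{C\ell_\ga}$, which holds because $\Ga$ is cocompact. \qed

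For $\Re(s)>s_0$ define
$$
Z_{H,\xi}(s)=\exp\Big(\sum_{[\ga]\in\CE_H}c_\xi(\ga)\frac{e^{-s\ell_\ga}}{\ell_\ga}\Big).
$$
For example, let $\Ga\bs X$ be a curve of curvature $-1$, with the $k$-th power of the canonical bundle as coefficients. Then $\xi=\frac12-k$, and $Z_{H,\xi}(s)^{-1}$ is Selberg's zeta function at $s+\frac12$.

\begin{theorem}\label{mero}
The function $Z_{H,\xi}$ extends meromorphically to $\C$. If $\ph$ is unitary, its zeros and poles lie in $\R\cup i\R$.
\end{theorem}

\prf {\it Step 1: a renewal kernel.} Fix a probability density $w_1\in C_c^\infty(1,2)$, with Laplace transform $\hat w_1$. We have $|\hat w_1(s)|<1$ for $\Re(s)\ge0$, $s\ne0$, and $\hat w_1$ decays rapidly in vertical strips. So there is $a>0$ such that the only zero of $1-\hat w_1$ in $\Re(s)\ge-a$ is a simple zero at $0$.

The function $r\sum_nw_1^{*n}(r)/n$ has Laplace transform $-\hat w_1'/(1-\hat w_1)$. Invert the transform and shift the contour to $\Re(s)=-a$. For $w(r)=\kappa w_1(\kappa r)$ with $\kappa>0$ this gives
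\begin{equation}\label{renewal}
\sum_{n\ge1}\frac{w^{*n}(r)}n=\frac{1+O(e^{-a\kappa r})}r .
\end{equation}

{\it Step 2: continuation.} Take $h\in\CP_{\eps_0/\kappa}$ with $h(0)=1$. On the graded space $U=W_\xi\otimes\wedge^*\bar\n_\C$ define, for $l=e^{rH}m$,
$$
\Psi_s(l)=w(r)e^{-sr}\,k_h(m)\otimes\delta(l)^{1/2}\wedge^*\!\Ad(l).
$$
This is an even endomorphism, and $\Psi_s$ has compact support in $L^+$. If $\eta$ has small support, then $\psi_s=\eta\Psi_s$ is supported in some $P_\theta$. Let $Q_s^\pm$ be the parts of $\pi(\psi_s)$ on the even and the odd part of $U$.

On $L^+$ we have $\Delta(l)=\delta(l)^{1/2}\det(1-\Ad l|\bar\n)$. Also $k_h^{*n}=k_{h^n}$ and $h^n\in\CP_{n\eps_0/\kappa}$. Hence $\str\Psi_s^{*n}=\Delta\cdot(w^{*n}e^{-sr}\otimes F_{h^n})$, and
$$
\tr^\flat(Q_s^+)^n-\tr^\flat(Q_s^-)^n=\mu_\CH(w^{*n}e^{-sr}).
$$

The flat traces are entire in $s$, and are $O(C^n)$ locally uniformly in $s$. So ${\det}^\flat(1-zQ_s^\pm)$ is holomorphic in $(z,s)$ near $\{0\}\times\C$. By Theorem \ref{entire} it is entire in $z$ for each $s$. Hartogs' lemma \cite[\S2.2]{Ho} shows that it is entire on $\C^2$. For $\Re(s)\gg0$ we have $\|\psi_s\|<1$, so there are no zeros with $|z|\le1$. Therefore
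\begin{equation}\label{sdet}
{\cal D}_\CH(s):=\frac{{\det}^\flat(1-Q_s^+)}{{\det}^\flat(1-Q_s^-)}=\exp\Big(-\sum_{n\ge1}\frac1n\,\mu_\CH(w^{*n}e^{-sr})\Big)
\end{equation}
for such $s$, and ${\cal D}_\CH$ is meromorphic on $\C$.

Take $\CH=L^2(\Ga\bs G,\ph)$. By Proposition \ref{lefschetz} and (\ref{renewal}), $\log(Z_{H,\xi}{\cal D}_\CH)$ is a Dirichlet series which converges absolutely for $\Re(s)>s_0-a\kappa$. So $Z_{H,\xi}$ is meromorphic in this half plane and has the same divisor there as ${\cal D}_\CH^{-1}$. As $\kappa$ is arbitrary, the first claim follows.

{\it Step 3: the radial part of $\Omega$.} We need Harish-Chandra's formula
\begin{equation}\label{radial}
\Delta\cdot(\Omega\Theta)|_{L^+}=(\Omega_L-|H_\rho|^2)(\Delta\cdot\Theta|_{L^+}),
\end{equation}
and we recall the proof because $G$ is disconnected. Write $\Theta(l;u)$ for the restriction of $R(u)\Theta$ to $L^+$. For $Y\in\n$, invariance gives $\Theta(l;\bar X_iY)=\Theta(l;(\Ad(l^{-1})Y)\bar X_i)$. It follows that
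$$
\sum_i\Theta(l;X_i\bar X_i)=\Theta(l;V(l)),\qquad V(l)=\sum_i[(1-\Ad l^{-1})^{-1}X_i,\bar X_i]\in\l .
$$
For $Y\in\l$ we have $B(V(l),Y)=\tr\big((1-\Ad l^{-1})^{-1}\ad Y\,|\,\n\big)$. This says that $V=H_\rho+\nabla\log\Delta$, the gradient being taken with respect to $B$. By (\ref{casimir}) the radial part of $\Omega$ is
$$
\Omega_L+2\nabla\log\Delta=\Delta^{-1}\circ\Omega_L\circ\Delta-\Delta^{-1}(\Omega_L\Delta).
$$
Now $\Delta$ is the supercharacter of $\delta^{1/2}\otimes H^*(\n,\C)$. By Kostant's theorem \cite{Ko}, $\Omega_L$ acts on this module by $|H_\rho|^2$. This proves (\ref{radial}).

{\it Step 4: the divisor.} Let $\ph$ be unitary and decompose $L^2(\Ga\bs G,\ph)=\bigoplus\CH_i$ into irreducibles. On $\CH_i$ the Casimir element is a real scalar $\omega_i$. By Lemma \ref{dirac}, $(\Omega_M-|H_\rho|^2)F_h=F_{h'}$ with $h'=(c-\xi^2-x^2)h$. So (\ref{radial}) and Lemma \ref{index}(a) give
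$$
\mu_{\CH_i}''=\nu_i^2\,\mu_{\CH_i},\qquad\nu_i^2=\omega_i-c+\xi^2\in\R .
$$
Thus $\mu_{\CH_i}$ is a linear combination of $e^{\pm\nu_ir}$, or of $1$ and $r$. The exponents which occur have real part at most $s_0$, by Proposition \ref{lefschetz}.

In the exponent of (\ref{sdet}), the function $e^{\nu r}$ contributes $\log(1-\hat w(s-\nu))$, and the function $r$ contributes $-\frac d{ds}\log(1-\hat w(s))$. By Step 1, ${\cal D}_{\CH_i}$ therefore has no zero or pole in $\Re(s)>s_0-a\kappa$, except possibly at $\pm\nu_i$.

Let $s$ lie in this half plane, with $s^2\notin\R$. The fixed vectors of $Q_s^\pm$ form a finite dimensional space, by Lemma \ref{quasi}, and this space is stable under the projections to the $\CH_i$. So only finitely many $\CH_i$ contain such a vector. Let $\CH'$ be the sum of the others. By Theorem \ref{entire}, ${\cal D}_{\CH'}$ is regular and nonzero at $s$. The function ${\cal D}_\CH$ is the product of ${\cal D}_{\CH'}$ and finitely many ${\cal D}_{\CH_i}$, so it is regular and nonzero at $s$ as well. \qed

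\begin{proposition}\label{detformula}
For $\Re(z)\gg0$,
$$
\log T(z)-\log T^{(2)}(z)=\sum_{H,\xi}\log Z_{H,\xi}\big(\sqrt{z+\xi^2}\big).
$$
\end{proposition}

\prf Apply $\CM$ to Theorem \ref{heat}. The nonelliptic sum vanishes to infinite order at $t=0$, so on it $\CM$ is integration against $-e^{-tz}dt/t$. By Proposition \ref{lefschetz} we may integrate term by term, using
$$
\int_0^\infty\frac{e^{-\ell^2/4t}}{\sqrt{4\pi t}}\,e^{-ts^2}\,\frac{dt}t=\frac{e^{-s\ell}}\ell .
$$
\qed

Let $n_{H,\xi}$ be the order of $Z_{H,\xi}$ at $s=|\xi|$, and read $n_{H,0}=0$ if $0$ is not an eigenvalue of $\Xi$. Put
$$
Z(s)=\prod_{H,\xi}Z_{H,\xi}(s+|\xi|),\qquad c(\Ga,\ph)=\prod_{H,\ \xi\ne0}(2|\xi|)^{n_{H,\xi}} .
$$
By Lemma \ref{index}(c) this $Z$ is the function of the introduction. We can now state the main results.

\begin{theorem}\label{main}
For every cocompact discrete $\Ga\subset G$, every $\tau$ and every finite dimensional representation $\ph$ of $\Ga$, the function $Z$ is meromorphic on $\C$. Its order at $0$ is
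$$
n_0=b-b^{(2)}+\frac12\sum_Hn_{H,0},
$$
and
$$
\lim_{s\to0}s^{-n_0}Z(s)=c(\Ga,\ph)\,\frac T{T^{(2)}} .
$$
\end{theorem}

\prf The continuation is Theorem \ref{mero}. By Proposition \ref{detformula} and analytic continuation,
$$
T(z)/T^{(2)}(z)=\prod_{H,\xi}Z_{H,\xi}\big(\sqrt{z+\xi^2}\big)\qquad(\Re(z)>0).
$$
Let $z\downarrow0$. By (\ref{T}) and (\ref{T2}) the left side is asymptotic to $z^{b-b^{(2)}}T/T^{(2)}$. Let $a_{H,\xi}$ be the leading coefficient of $Z_{H,\xi}$ at $|\xi|$. The corresponding factor on the right is asymptotic to $a_{H,\xi}(z/2|\xi|)^{n_{H,\xi}}$ if $\xi\ne0$, and to $a_{H,0}\,z^{n_{H,0}/2}$ if $\xi=0$. Compare exponents and coefficients. \qed

Finally let $\Ga'$, $F$, $g$ and the unitary representation $\ph$ be as in Section 1.1. Define $Z^g_{H,\xi}$ by the same series as $Z_{H,\xi}$, taken over the $\Ga$-conjugacy classes in $g\Ga$. Put $Z^g(s)=\prod_{H,\xi}Z^g_{H,\xi}(s+|\xi|)$.

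\begin{theorem}\label{equiv}
Let $g\in\Ga'$ be arbitrary.
\begin{itemize}
\item[(a)] The logarithmic derivative of $Z^g_{H,\xi}$ is meromorphic on $\C$, with simple poles which lie in $\R\cup i\R$. Each residue, as a function of $g$, is a virtual character of $F$. The functions $Z^g_{H,\xi}$ and $Z^g$ are meromorphic exactly when the residues of their logarithmic derivatives are integers. This is the case if all characters of $F$ are integral at $g$, for instance if $g$ has order two in $F$.
\item[(b)] Let $n^g_{H,\xi}$ be the residue at $|\xi|$. Put $n_0^g=\sum n^g_{H,\xi}$ and $c^g=\prod_{\xi\ne0}(2|\xi|)^{n^g_{H,\xi}}$. Then $n_0^g=b_g-b_g^{(2)}+\frac12\sum_Hn^g_{H,0}$. The function $Z^g$ continues holomorphically to the quadrant $\Re(s)>0$, $\Im(s)>0$, and as $s\to0$ in this quadrant,
$$
s^{-n_0^g}Z^g(s)\longrightarrow c^g\,\frac{T_g}{T_g^{(2)}} .
$$
\end{itemize}
\end{theorem}

\prf Let $Z^\chi_{H,\xi}$ be the zeta function of $(\Ga',\ph\otimes\bar\chi)$. Lemma \ref{reduce} gives
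$$
\log Z^g_{H,\xi}=\sum_\chi\chi(g)\log Z^\chi_{H,\xi} .
$$
So (a) follows from Theorem \ref{mero}, and $\log Z^g_{H,\xi}$ continues holomorphically to the quadrant.

The functions $\log T_g(z)$ and $\log T^{(2)}_g(z)$ decompose in the same way. Hence Proposition \ref{detformula} holds with $g$ inserted. By continuation it holds for all $z$ in the quadrant, since then $\sqrt{z+\xi^2}-|\xi|$ lies in the quadrant too. As $s\to0$ there,
$$
\log Z^g_{H,\xi}(|\xi|+s)=n^g_{H,\xi}\log s+\alpha_{H,\xi}+o(1)
$$
with constants $\alpha_{H,\xi}$. Let $z\to0$ and compare as in the preceding proof. This gives the formula for $n_0^g$, and
$$
\sum_{H,\xi}\alpha_{H,\xi}=\log c^g+\log T_g-\log T_g^{(2)},
$$
which is (b). \qed

The integrality condition in (a) cannot be dropped. Take a curve with an automorphism $g$ of order $n\ge3$, trivial $\tau$, and the character $\ph$ of $\Ga'/\Ga=\langle g\rangle$ with $\ph(g)=e^{2\pi i/n}$. Selberg's zeta function twisted by $\ph\otimes\bar\chi$ vanishes at $1$ only for $\chi=\ph$, and then simply. So $n_0^g=-e^{2\pi i/n}$, and $Z^g$ is branched at $0$.

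\end{document}
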